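# $\mathbb E_3$-quotients of complex bordism and their Real lifts

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which quotients of $MU_{(p)}$ by polynomial generators admit $\mathbb E_3$-$MU$-algebra structures. At $p=2$ we show that every such structure lifts to an $\mathbb E_{1+2\sigma}$-algebra structure on the corresponding quotient of Real bordism. For truncated Brown–Peterson spectra this addresses two problems of Hahn and Wilson. The algebras are cut out of Thom spectra over Wilson spaces.

## 1. Introduction

Let $\sigma$ be the sign representation of $C_2$ and $\rho=1+\sigma$. Hahn and Wilson [HW] proved that, for every $p$ and $n$, *some* form of $BP\langle n\rangle$ is an $\mathbb E_3$-$MU$-algebra. They left two problems.

1. Which forms admit an $\mathbb E_3$-algebra structure? This is [HW, Question 1.0.12], stated there over $BP$. By work of Strickland [St], the Hazewinkel and Araki forms at $p=2$ do not in general.
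2. Is $BP_{\mathbb R}\langle n\rangle$ an $\mathbb E_{1+2\sigma}$-$MU_{\mathbb R}$-algebra [HW, Remark 1.0.14]? Its fixed points would then be an associative ring spectrum.

### Previous results

Hahn–Shi [HS], Basu–Das [BD] and Quinn–Zhu [QZ3] constructed $\mathbb E_\sigma$-structures on quotients of Real bordism and its periodic version. Those of [QZ3] cover all $BP_{\mathbb R}\langle n\rangle$. An $\mathbb E_\sigma$-structure gives no multiplication on fixed points.

Commutative models exist for $n\le2$ [HM], and $BP_{\mathbb R}$ is an $\mathbb E_{2\rho}$-algebra [QZ2]. Kitchloo–Lorman–Wilson [KLW] showed that $ER(n)$ is a homotopy ring up to phantom maps. Cranford [Cr] exhibited $H\mathbb Z_{(p)}$ as an $\mathbb E_3$-$MU_{(p)}$-Thom spectrum.

The introduction of [QZ3] announces work of Carrick, Hill, Quinn, Stewart and Zhu which solves the existence problem (2), and makes $BP^{((G))}\langle n\rangle$ associative, using equivariant André–Quillen homology and centers. To my knowledge that work has not appeared. I claim no priority for those two existence statements, which receive a different proof here. The new results are that **every** $\mathbb E_3$-structure lifts, that this holds for all quotients by generators, and the determination of the quotients that carry such structures.

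### Results

Let $R=MU_{(p)}$, so that $R_*=\mathbb Z_{(p)}[x_1,x_2,\dots]$ with $|x_j|=2j$. Put $\mathfrak m=(p,x_1,x_2,\dots)$. A *generator* is an element of $R_{2j}\setminus\mathfrak m^2$ with $j\geq1$.

For $J\subseteq\{1,2,\dots\}$, an ideal has *type $J$* if it equals $(y_j:j\in J)$ for generators $y_j\in R_{2j}$. An $\mathbb E_3$-$R$-algebra $B$ *realizes* an ideal $I$ if its unit induces $R_*/I\cong B_*$. At $p=2$, each $y\in R_{2j}$ has a unique lift $\bar y\in\pi^{C_2}_{j\rho}MU_{\mathbb R(2)}$.

**Theorem A.** *Let $p=2$ and let $I=(y_j:j\in J)$ have type $J$. Every $\mathbb E_3$-$R$-algebra realizing $I$ is the underlying algebra of an $\mathbb E_{1+2\sigma}$-$MU_{\mathbb R(2)}$-algebra structure on*
$$MU_{\mathbb R(2)}/(\bar y_j:j\in J).$$
*Hence this quotient has such a structure if and only if $I$ is realizable.*

Put $\lambda(j)=pj+p-1$, and call $J$ *closed* if $\lambda(J)\subseteq J$. In that case let $K=J\setminus\lambda(J)$. Each $j\in J$ is uniquely $\lambda^{d(j)}(k)$ with $k\in K$ and $d(j)\geq 0$.

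Let $\Lambda=\mathbb Z_{(p)}[x_i:i\notin J]$. Each ideal of type $J$ is $(x_j-c_j:j\in J)$ for a unique sequence $c_j\in\Lambda_{2j}$. Call a finite initial segment *admissible* if it extends to the sequence of a realizable ideal.

**Theorem B.** *At any prime, realizable ideals of type $J$ exist if and only if $J$ is closed. For closed $J$:*

1. *If $j\in J$ and $(c_i)_{i<j}$ is admissible, the elements $c_j$ for which $(c_i)_{i\le j}$ is admissible form exactly one coset of $p^{d(j)}\Lambda_{2j}$.*
2. *A sequence is realizable if and only if all its initial segments are admissible.*

I do not give a closed formula for these cosets, but there is an algebraic criterion for realizability. Let $\hat R=L_{K(1)}MU$, so that $\hat R_*=MU_*[v_1^{-1}]^\wedge_p$. Let $\psi$ be its Frobenius power operation, acting on $\hat R_{2j}=\widetilde{\hat R}{}^0(S^{2j})$.

Write $MU_*MU=MU_*[b_1,b_2,\dots]$ with the standard generators. An additive map $\alpha:MU_*\to\hat R_{*+2k}$ determines a unique left $MU_*$-linear map $\tilde\alpha:MU_*MU\to\hat R_*\otimes\mathbb Q$ with $\tilde\alpha\eta_R=\alpha$. Call $\alpha$ *$k$-integral* if
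$$\tilde\alpha\big(b_{i_1}\cdots b_{i_l}\,\eta_R(z)\big)\in\hat R_*\qquad\text{whenever } z\in MU_{2q}\text{ and } l\le k+1+q .$$

**Theorem C.** *Let $J$ be closed with $1\notin J$. An ideal $I$ of type $J$ is realizable if and only if, for each $k\in K$, there is an additive map $a:MU_*\to I$ of degree $2k$ such that $a(1)$ is a generator and $(1-\psi/p)\circ a$ is $k$-integral.*

Forms of $BP\langle n\rangle$ correspond to ideals of type $J_n=\{j\geq 1\}\setminus\{p^i-1:1\le i\le n\}$. This set is closed.

**Corollary D.** *Let $n\geq1$.*

1. *Uncountably many forms of $BP_{\mathbb R}\langle n\rangle$ are $\mathbb E_{1+2\sigma}$-$MU_{\mathbb R}$-algebras, namely those satisfying the criterion of Theorem C. For these forms, $BP_{\mathbb R}\langle n\rangle^{C_2}$ and $ER(n)=(BP_{\mathbb R}\langle n\rangle[\bar v_n^{-1}])^{hC_2}$ are $\mathbb E_1$-rings.*
2. *At any prime, consider the ideals $(v_i-c_i:i>n)\subset BP_*$ with $c_i\in\mathbb Z_{(p)}[v_1,\dots,v_n]$. Those realized by $\mathbb E_3$-$BP$-algebras satisfy Theorem B(1) and (2), with modulus $p^{\,i-n-1}$ for $c_i$.*

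Section 7 also treats the Hill–Hopkins–Ravenel quotients for larger cyclic $2$-groups.

### Method

Basu and Das [BD], extending [BSS], realize quotients as Thom spectra of $(\rho-1)$-fold loop maps. The deloopings are built from multiples of $\rho$, so evenness removes all obstructions. We use this idea with $2\rho-1=1+2\sigma$ in place of $\rho-1$, and with Wilson spaces in place of Grassmannians.

The resulting Thom spectra are too large. We cut them down with an $\mathbb E_4$-idempotent, obtained by adapting the cellular arguments of Priddy [Pr] and Hu–Kriz–May [HKM]. Wilson spaces were used to build structured maps in [HRW], and lifting an idempotent to the Real setting is the method of [QZ1, QZ2] for $BP_{\mathbb R}$.

**Conventions.** Homology has $\mathbb Z_{(p)}$ coefficients unless stated otherwise. We write $s$ for homology suspension and suppress signs that play no role.

In §§2–4 and §7 we also allow $R=MU_{(2)}^{\wedge m}$, the underlying ring of $MU^{((G))}_{(2)}$ for a cyclic $2$-group $G=\langle\gamma\rangle$ of order $2m$. Then $\mathfrak m$ is the maximal homogeneous ideal of $R_*$, and $y$ is a *generator* if $y,\gamma y,\dots,\gamma^{m-1}y$ are independent in $\mathfrak m/\mathfrak m^2$. Generators exist in each positive even degree [HHR, §5.4]. Since $R_*$ is polynomial, generators of distinct degrees form a regular sequence.

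## 2. Wilson spaces

Fix a closed set $J$. Put
$$W_k=\Omega^\infty\Sigma^{2k}MU,\qquad W=\prod_{k\in K}W_k,\qquad W'=B^2W,\qquad W''=B^4W .$$
We use two classical results.

* For $k\geq1$, the integral homology of $W_k$ is free, even and of finite type, and $H_*W_k$ is a bipolynomial Hopf algebra [Wi, RW2].
* Such a Hopf algebra over $\mathbb Z_{(p)}$ is a tensor product of Witt Hopf algebras $\mathbb Z_{(p)}[a_0,a_1,\dots]$ [RW1]. The primitives of each factor have basis $w_i=\sum_{l\le i}p^la_l^{p^{i-l}}$.

Let $S\to W''$ be a wedge of some of the bottom cells $S^{2k+4}\to W_{k+2}$. The pair $(W'',S)$ has free even homology, so it has no odd cohomology with any coefficients. Obstruction theory gives:

**(O)** Every lifting problem for $(W'',S)$ against a fibration of simply connected spaces, whose fibre has only even homotopy groups, has a solution.

**Lemma 2.1.** *Let $Y$ be a connected infinite loop space with $H_*Y$ polynomial of finite type on even generators. Then $s^2$ maps the indecomposables $QH_*Y$ isomorphically onto the primitives of $H_{*+2}B^2Y$. These form a direct summand.*

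*Proof.* The bar spectral sequence for $BY$ is exterior on classes of filtration one, so it collapses. Thus $H_*BY$ is torsion-free, and hence exterior on the suspended generators.

The bar spectral sequence for $B^2Y$ is then a divided power coalgebra on the double suspensions. It is even, so it collapses. Its primitives are exactly the classes of filtration one, and suspensions are primitive. Finally, the primitives are the kernel of a map of free modules of finite type, so they form a summand. ∎

On mod $p$ classes of degree $2j$ or $2j+1$, let $\xi$ be the Dyer–Lashof operation $Q^{j+1}$, or $Q^{2j+2}$ if $p=2$. It lands in degree $2\lambda(j)$ or $2\lambda(j)+1$ respectively. It is natural for maps of $\mathbb E_3$-$\mathbb F_p$-algebras. On the homology of a connected infinite loop space it is additive and preserves decomposables, and for $x$ of even degree
$$s\xi x=\xi sx,\qquad s^2\xi x=(s^2x)^p. \tag{2.1}$$
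See [CLM, BMMS]. Write $Q=QH_*W$.

**Lemma 2.2.** *The operation $\xi$ is injective on $Q/p$. An element of $Q/p$ lies in $\xi^i(Q/p)$ if and only if it has a lift $q\in Q$ with $s^4q\in p^iH_*W''$.*

*Proof.* Decompose $H_*W'$ into Witt Hopf algebras, with generators $a_{\beta,l}$ and primitives $w_{\beta,l}$. By Lemma 2.1, $Q$ has a basis $q_{\beta,l}$ with $s^2q_{\beta,l}=w_{\beta,l}$. Since $w_{\beta,l+1}\equiv w_{\beta,l}^p \pmod p$, formula (2.1) gives $\xi q_{\beta,l}=q_{\beta,l+1}$ in $Q/p$.

Suspension kills decomposables, so $s^4q_{\beta,l}=p^ls^2a_{\beta,l}$. By Lemma 2.1 for $W'$, the classes $s^2a_{\beta,l}$ are part of a basis of $H_*W''$. Both claims follow. ∎

## 3. A polynomial retract

Let $X=R[W]=R\wedge W_+$, with augmentation $\varepsilon$ and augmentation ideal $\tilde X$. Then $X_*$ is a free, even $R_*$-module, and $\mathbb Z_{(p)}\otimes_{R_*}X_*=H_*W$. For $t\in\tilde X_*$, write $[t]$ for its image in $Q$. For $k\in K$, let $t_k\in\tilde X_{2k}$ be the class of the bottom cell of $W_k$.

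**Proposition 3.1.** *There is a retract $\iota:P\to X$ of augmented $\mathbb E_4$-$R$-algebras, and there are classes $t_j\in\tilde P_{2j}$ for $j\in J$, extending the $t_k$, such that:*

1. *$P_*=R_*[t_j:j\in J]$ is polynomial;*
2. *$[t_{\lambda(j)}]=\xi[t_j]$ in $Q/p$;*
3. *$s^4[t_j]$ is divisible by $p^{d(j)}$ and not by $p^{d(j)+1}$.*

We use the cell theory of augmented $\mathbb E_4$-$R$-algebras whose augmentation ideals have homotopy in positive degrees [BM; GKR, §11]. Let $T_*(A)$ be the homotopy of $\mathbb Z_{(p)}\otimes_R\mathrm{Ind}(A)$, where $\mathrm{Ind}$ denotes derived indecomposables. It is computed by cellular chains.

The Hurewicz theorem says that if $\pi_i(A',A)=0$ for $i<n$, then $\pi_i(A',A)\to T_i(A',A)$ is an isomorphism for $i\le n$. Consequently $T_*$ detects equivalences. Also, if $T_*(A',A)$ is free and even, then $A'$ is built from $A$ with even cells: one repeatedly attaches cells along a basis of the lowest relative group.

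For an $R$-module $M$, augmented $\mathbb E_4$-maps $X\to R\oplus M$ are four-fold loop maps $W\to\Omega^\infty M$. These are pointed maps $W''\to\Omega^\infty\Sigma^4M$. Hence
$$T_*(X)=\tilde H_{*+4}W'',$$
and the Hurewicz map is $t\mapsto s^4[t]$.

*Proof of Proposition 3.1.*

**Construction.** Let $F=P_0$ be the free algebra on the classes $t_k$. Obtain $P_n$ from $P_{n-1}$ by attaching $2n$-cells along a minimal generating set of the $\mathbb Z_{(p)}$-module $\pi_{2n-1}P_{n-1}$. This module is finitely generated, because the cell filtration has as associated graded a free algebra on finitely many classes in each positive degree.

Put $P=\operatorname{colim}P_n$. Then $P_*$ is even, and $\pi_i(P,P_n)=0$ for $i\le 2n+1$. The module
$$C_n=\pi_{2n}(P_n,P_{n-1})=T_{2n}(P,F)$$
is free on the new cells. By minimality,
$$\partial:C_n\to\pi_{2n-1}P_{n-1}\ \text{ is an isomorphism mod }p. \tag{3.1}$$

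**Every self-map $g$ of $P$ under $F$ is an equivalence.** Since $\pi_{2n}(P,P_n)=0$, the map $g$ restricts inductively to self-maps $g_n$ of $P_n$. Suppose $g_{n-1}$ is an equivalence. By (3.1), $g_n$ is an isomorphism on $C_n/p$, hence on $C_n$, hence on $T_*(P_n)$. Thus every $g_n$ is an equivalence, and so is $g$.

**The retraction.** Since $X_*$ is even, $F\to X$ extends to $\iota:P\to X$. The map $T_*F\to T_*X$ is the split inclusion of the bottom cells, so $X$ is built from $F$ with even cells. Since $P_*$ is even, there is a map $r:X\to P$ under $F$.

The composite $r\iota$ is an equivalence, so we may adjust $r$ to get $r\iota\simeq\mathrm{id}$. Put $e=\iota r$. This idempotent acts on $H_*W$, on $Q$ and on $T_*X$. It commutes with $\xi$ and with $s^4$.

**The generators.** Let $x\in\tilde P_{2n}$. It lifts to $P_n$, and its image in $C_n$ lies in $\ker\partial\subseteq pC_n$. So, after subtracting a multiple of $t_n$ if $n\in K$, its Hurewicz image in $T_{2n}P$ is divisible by $p$.

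For this modified $x$, Lemma 2.2 gives $[x]=\xi y$ in $Q/p$. Applying $e$ gives $[x]=\xi(ey)$. By induction on degree, $eQ/p$ is spanned by the classes $\xi^i[t_k]$. These are nonzero by Lemma 2.2 and have distinct degrees, so they form a basis. Choose $t_{\lambda^i(k)}\in\tilde P_*$ lifting $\xi^i[t_k]$. This gives (2).

The algebra $\mathbb F_p\otimes_{R_*}P_*$ is a retract of $H_*(W;\mathbb F_p)$ with indecomposables $eQ/p$, so the $t_j$ generate it. They are algebraically independent, being part of a system of polynomial generators of $H_*(W;\mathbb F_p)$. As a retract of $X_*$, the module $P_*$ is free of finite type over $R_*$. Nakayama's lemma now gives (1).

**Divisibility.** Apply $e$ to the two conditions in Lemma 2.2. An element of $eQ/p$ lies in $\xi^i(eQ/p)$ exactly when it has a lift $q\in eQ$ with $p^i\mid s^4q$. In degree $2j$, the module $eQ$ is free of rank one on $[t_j]$. The reduction of $[t_j]$ lies in $\xi^i(eQ/p)$ exactly when $i\le d(j)$. This gives (3). ∎

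## 4. Thom spectra

Consider the abelian group
$$\Gamma=[W'',B^4GL_1R].$$
An element of $\Gamma$ is equivalently a homotopy class of four-fold loop maps $\varphi:W\to GL_1R$, or of $\mathbb E_4$-$R$-algebra maps $f:X\to R$.

On $\tilde X$, the map $f$ is the cohomology class $\varphi-1\in\tilde R^0(W)$. In particular, the composite $\pi_iW\to\tilde X_i\to R_i$ is $\pi_i\varphi$. By (O), the values $f(t_k)$ for $k\in K$ can be prescribed arbitrarily. Call $f$ *good* if they are all generators.

Using $f$ on the left and $\varepsilon$ on the right, form the map of $\mathbb E_3$-$R$-algebras
$$A(f)=R\otimes_PR\longrightarrow R\otimes_XR=\mathrm{Th}(f).$$

The target is the Thom spectrum of the three-fold loop map $B\varphi:BW\to BGL_1R$. Indeed, in spaces over $BGL_1R$, the map $B\varphi$ is the bar construction $B(*,W,*)$. Here $W$ lies over the base point, and its two maps to $*$ are given by $\varphi$ and by the trivial null-homotopy. The Thom spectrum functor is symmetric monoidal and preserves colimits [ABG].

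The $1$-skeleton of the bar construction for $\mathrm{Th}(f)$ is
$$M=\operatorname{cofib}(f:\tilde X\to R). \tag{4.1}$$
In particular, the unit of $\mathrm{Th}(f)$ kills $f(\tilde X_*)$.

We need a suspension map for rings. Let $E\to\mathbb F_p$ be a map of connective $\mathbb E_\infty$-rings, and let $E\to N$ be a map of $E$-modules with fibre $L$. For $i\geq1$ there is a natural map
$$s:\pi_iL\to\pi_i(\mathbb F_p\otimes_EL)\cong\pi_{i+1}(\mathbb F_p\otimes_EN). \tag{4.2}$$
Taking $N=\mathbb F_p$ gives $s:E_i\to\pi_{i+1}(\mathbb F_p\otimes_E\mathbb F_p)$. For $E=R$ this kills $\mathfrak m^2$. For a group ring $E=\mathbb F_p[Y]$ it is the homology suspension.

**Lemma 4.1.** *The map $\xi s:(\mathfrak m/\mathfrak m^2)_{2j}\to\pi_{2\lambda(j)+1}(\mathbb F_p\otimes_R\mathbb F_p)$ is injective for $j\geq1$.*

*Proof.* For $R=MU_{(p)}$, the ring $\pi_*(\mathbb F_p\otimes_R\mathbb F_p)$ is exterior on a class of degree one and the classes $sx_j$. Modulo decomposables, $\xi sx_j$ is a unit multiple of $sx_{\lambda(j)}$. This is [HW, Lemma 2.4.1], which rests on computations of Steinberger and Kochman.

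In general, the Thom isomorphism gives $R\simeq MU_{(p)}[Y]$ as $\mathbb E_\infty$-rings, with $Y=BU^{m-1}$. The maps $R\to MU_{(p)}$ and $R\to\mathbb F_p[Y]$ identify
$$(\mathfrak m/\mathfrak m^2)_{2j}\cong\mathbb F_p\{x_j\}\oplus QH_{2j}(Y;\mathbb F_p).$$
By naturality it remains to treat a nonzero $q$ in the second summand. We have $s(\xi sq)=(s^2q)^p$. This is nonzero by Lemma 2.1, because $H_*(BSU^{m-1};\mathbb F_p)$ is polynomial. ∎

**Proposition 4.2.** *If $f$ is good, then $f(t_j)$ is a generator for every $j\in J$, and*
$$\pi_*A(f)=R_*/I(f),\qquad\text{where } I(f)=(f(t_j):j\in J).$$

*Proof.* The space of $\mathbb E_4$-$\mathbb F_p$-algebra maps $\mathbb F_p[W]\to\mathbb F_p$ is contractible, since $W$ is connected. So $f$ and $\varepsilon$ agree after base change to $\mathbb F_p$, and $\mathbb F_p\otimes_R\mathrm{Th}(f)\simeq\mathbb F_p[BW]$ as $\mathbb E_3$-algebras. The map $\mathrm{Th}(f)\to\tau_{\le0}\mathrm{Th}(f)=\mathbb Z_{(p)}\to\mathbb F_p$ therefore gives an $\mathbb E_3$-$\mathbb F_p$-algebra map
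$$\theta:\mathbb F_p[BW]\to\mathbb F_p\otimes_R\mathbb F_p .$$

After base change, $M\to\mathrm{Th}(f)$ is the map induced by $\Sigma W\to BW$. Naturality of (4.2) for $M\to\mathbb F_p$ thus gives $\theta(s[t])=sf(t)$ for $t\in\tilde X_*$. Using (2.1) and Proposition 3.1(2),
$$sf(t_{\lambda(j)})=\theta(s\xi[t_j])=\xi\,\theta(s[t_j])=\xi sf(t_j).$$

Both $s$ and $\xi$ are linear and commute with $\gamma$. By Lemma 4.1, if $f(t_j)$ is a generator, then so is $f(t_{\lambda(j)})$. Hence all the $f(t_j)$ are generators, and they form a regular sequence. The Koszul complex then shows that the Künneth spectral sequence for $A(f)$ is concentrated in $\operatorname{Tor}_0=R_*/I(f)$. ∎

From here to the end of §6, let $R=MU_{(p)}$.

**Proposition 4.3.** *Let $J$ be any set of positive integers, and let $B$ realize an ideal $I=(y_j:j\in J)$ of type $J$. Then $J$ is closed, and $B\simeq A(f)$ as $\mathbb E_3$-$R$-algebras for a good $f$ with $f(\tilde X_*)\subseteq I$.*

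*Proof.* Consider the $\mathbb E_3$-space of pairs consisting of an invertible $R$-module $L$ and a map $L\to B$. Let $Z$ be its unit component. By [AB, Theorem 3.5], $\mathbb E_3$-$R$-algebra maps $\mathrm{Th}(f)\to B$ correspond to $\mathbb E_3$-lifts of $B\varphi$ along $Z\to BGL_1R$.

The space of pairs has fibre $\Omega^\infty B$ over $R$. The connecting map on homotopy groups is induced by the unit $R\to B$, which is onto on homotopy and bijective in degree zero. So $\pi_{i+1}Z\cong I_i$. Thus $B^3Z$ has only even homotopy groups, with $\pi_{2k+4}B^3Z=I_{2k}$.

Form $W$ and $X$ from any closed set whose associated set $K$ lies in $J$. By (O), the classes $y_k$ for $k\in K$ extend to a map $W''\to B^3Z$. Its image in $\Gamma$ is a good $f$, and it provides an $\mathbb E_3$-map $\mathrm{Th}(f)\to B$. By (4.1), $f(\tilde X_*)\subseteq I$.

First take the closed set $\{\lambda^i(j):i\geq0\}$ for a given $j\in J$. By Proposition 4.2, $I$ contains a generator of degree $2\lambda(j)$. Hence $\lambda(j)\in J$, and $J$ is closed.

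Now take $J$ itself. The composite $A(f)\to\mathrm{Th}(f)\to B$ induces a surjection $R_*/I(f)\to R_*/I$. In each degree these are free $\mathbb Z_{(p)}$-modules of the same finite rank, so the composite is an equivalence. ∎

Propositions 4.2 and 4.3 prove the first sentence of Theorem B.

## 5. The congruences

Write $Y\langle n\rangle$ for the $(n-1)$-connected cover of $Y$. We use the following observation.

**(L)** Let $N$ be an $R$-module. Suppose a class in $\tilde N^0(W)$ lifts to $\tau_{\geq2j}N$, with leading term $u\in H^{2j}(W;N_{2j})$. Then the induced map $\tilde X_*\to N_*$ is zero below degree $2j$, and is evaluation of $u$ in degree $2j$.

This holds because $R$ acts on the bottom homotopy group of $\tau_{\geq 2j}N$ through $\mathbb Z_{(p)}$.

**Lemma 5.1.** *Let $B$ be an $\mathbb E_3$-$R$-algebra with even, torsion-free homotopy. Let $j\in J$, and let $g:X\to B$ be an $\mathbb E_3$-$R$-algebra map that vanishes on $\tilde X_i$ for $i<2j$. Then $g(t_j)\in p^{d(j)}B_{2j}$.*

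*Proof.* The map $g$ corresponds to a three-fold loop map $W\to SL_1B$. Its double delooping is an H-map $h:W'\to Y=B^2SL_1B$, which is zero on homotopy groups below degree $2j+2$.

We lift $h$ to an H-map into $Y\langle2j+2\rangle$. Suppose it has been lifted to an H-map into $Y\langle n\rangle$, with $n<2j+2$ even. The resulting class in $H^n(W';\pi_nY)=\operatorname{Hom}(H_nW',\pi_nY)$ is primitive, so it kills decomposables. It also kills the Hurewicz image. Together these span $H_nW'$ rationally, so the class is zero and $h$ lifts to $Y\langle n+2\rangle$. The lift is an H-map because $H^{n-1}(W'\times W';\pi_nY)=0$.

We end with a primitive class $u\in H^{2j+2}(W';B_{2j})$. Looping twice and using (L) gives $g(t_j)=\langle u,s^2[t_j]\rangle$. By Proposition 3.1(3) and Lemma 2.1 for $W'$, the class $s^2[t_j]$ is divisible by $p^{d(j)}$ modulo decomposables. Since $u$ kills decomposables, the result follows. ∎

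The next lemma is analogous to the Chadwick–Mandell computation for $\mathbb E_4$-genera [CM, §6].

**Lemma 5.2.** *Let $f\in\Gamma$, $j\in J$ and $z\in R_{2j}$. There is an $f'\in\Gamma$, with the same image as $f$ in $[W'',\tau_{<2j+4}B^4GL_1R]$, such that*
$$f'(t_j)=f(t_j)+p^{d(j)}z,$$
*and $f'(t_i)=f(t_i)$ whenever $i<j$ or $i\in K\setminus\{j\}$.*

*Proof.* By Proposition 3.1(3), choose $u\in H^{2j+4}(W'';R_{2j})$ with $\langle u,s^4[t_j]\rangle=p^{d(j)}z$. By (O), lift $u$ to a map $h:W''\to(B^4GL_1R)\langle2j+4\rangle$ that is null on the bottom spheres with $k\neq j$.

Put $f'=f+h$ in $\Gamma$. If $\varphi,\chi\in R^0(W)$ correspond to $f$ and $h$, then $f'$ corresponds to $\varphi\chi$. Applying (L) to $\varphi\chi-\varphi=\varphi(\chi-1)$ gives the claims in degrees at most $2j$. On bottom spheres the values add, which gives the rest. ∎

*Proof of Theorem B.* If $f$ is good and $I(f)$ has sequence $c$, then
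$$f(t_j)\equiv u_j(x_j-c_j)\pmod{(x_i-c_i:i<j)} \tag{5.1}$$
for a unit $u_j\in\mathbb Z_{(p)}$.

(1) Let $c$ and $c'$ be realizable sequences that agree below $j$, with ideals $I$ and $I'$. Let $B$ realize $I$, and choose $f'$ for $I'$ by Proposition 4.3. The two ideals agree below degree $2j$, so Lemma 5.1 applies to the composite $X\xrightarrow{f'}R\to B$. By (5.1), this composite sends $t_j$ to a unit multiple of $c_j-c'_j$ in $B_{2j}=\Lambda_{2j}$. Hence $c_j\equiv c_j'\pmod{p^{d(j)}}$.

Conversely, let $f$ be good with sequence $c$, and let $w\in\Lambda_{2j}$. Apply Lemma 5.2 with $z=-u_jw$. Since $\Lambda_{2j}\subseteq\mathfrak m^2$, the new element is good. By (5.1), its sequence agrees with $c$ below $j$ and has $j$-th term $c_j+p^{d(j)}w$.

(2) Suppose all initial segments of $c$ are admissible. Start with any good element of $\Gamma$. By (1) and Lemma 5.2, we can correct the terms of its sequence to those of $c$, in increasing order.

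The images of these elements in each set $[W'',\tau_{\le n}B^4GL_1R]$ are eventually constant. By the Milnor sequence, some $f\in\Gamma$ has these limiting images. Each value $f(t_j)$ depends only on the truncation in degrees at most $2j+4$. So $f$ is good and has sequence $c$. The converse holds by definition. ∎

*Proof of Corollary D(2).* By [BM] there are $\mathbb E_4$-maps $\mu:BP\to R$ and $\nu:R\to BP$ with $\nu\mu\simeq\mathrm{id}$. Take $x_{p^i-1}=\mu(v_i)$, and choose the other $x_j$ in $\ker\nu_*$. Let $J=\{p^i-1:i>n\}$, so that $d(p^i-1)=i-n-1$.

Base change along $\mu$ or $\nu$ preserves $\mathbb E_3$-algebras, and the defining sequences remain regular. So $\mu$ carries sequences realizable over $BP$ to sequences realizable over $R$, and $\nu$ carries those realizable over $R$ to those realizable over $BP$. Since $\nu\mu=\mathrm{id}$, both parts of Theorem B pass to $BP$. ∎

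## 6. The algebraic criterion

We use Rezk's logarithm, in the spirit of [AHR]. It gives a map of spectra $\ell:gl_1R\to\hat R$ which is $1-\psi/p$ on positive homotopy groups [Re, Theorem 1.9].

**Lemma 6.1.** *For $j\geq2$, the map $\ell:R_{2j}\to\hat R_{2j}$ is injective with torsion-free cokernel.*

*Proof.* The ring $\hat R_*$ is a summand of the homotopy of the $\mathbb E_\infty$-$\hat R$-algebra $L_{K(1)}MUP$, which has a unit $\beta$ in degree two. As a class on $S^2$, $\beta$ has zero cup square, so $p\mid\psi(\beta)$. Since $\psi$ is multiplicative, it is divisible by $p^j$ on $\hat R_{2j}$.

For $j\geq2$, the map $\ell$ therefore reduces mod $p$ to the injection $R_{2j}/p\to\hat R_{2j}/p$. Its source is finitely generated and free, and its target is torsion-free. The lemma follows. ∎

Let $D=QMU_*(W_{k+1})$. Stabilization gives a map $D\to MU_{*-2k-2}MU$, which is a rational isomorphism. By [RW2], the Hopf ring $MU_*(W_*)$ is generated by the classes $[z]$ for $z\in MU_*$ and the classes coming from $\mathbb{CP}^\infty\to W_1$.

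So $D$ is spanned by circle products of $[z]$, for $z\in MU_{2q}$, with $k+1+q$ positive-degree classes from $\mathbb{CP}^\infty$. The latter stabilize to $1,b_1,b_2,\dots$. It follows that $\alpha$ is $k$-integral exactly when $\tilde\alpha$ carries $D$ into $\hat R_*$.

**Lemma 6.2.** *Let $k\geq2$. An additive map $a:MU_*=\pi_{*+2k}W_k\to R_{*+2k}$ is induced by a four-fold loop map $W_k\to GL_1R$ if and only if $\ell a$ is $k$-integral.*

*Proof.* Suppose $\varphi$ induces $a$. Then $\ell\circ B^2\varphi$ is a primitive class in $\hat R^2(W_{k+1})$. It gives an $MU_*$-linear map $D\to\hat R_*$ which is $\ell a$ on the Hurewicz image. Hence $\ell a$ is $k$-integral.

Conversely, suppose $\ell a$ is $k$-integral, and let $u:D\to\hat R_{*-2}$ be the resulting map. Suppose that $a$ vanishes in target degrees below $2j$, as it does for $j=k$. The Hurewicz image generates $D$ rationally, so $u$ vanishes below degree $2j+2$. In degree $2j+2$ it therefore factors through $QH_{2j+2}W_{k+1}$.

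The Hurewicz image spans this last module rationally. By Lemma 6.1, in this degree $u=\ell u_0$ for a map
$$u_0:QH_{2j+2}W_{k+1}\to R_{2j}$$
which agrees with $a$ on homotopy. By Lemma 2.1, $u_0$ extends along $s^2$ to a class in $H^{2j+4}(W_{k+2};R_{2j})$. By (O), this class lifts to a map
$$h_j:W_{k+2}\to(B^4GL_1R)\langle2j+4\rangle .$$

The effect $a_j$ of $h_j$ on homotopy agrees with $a$ in target degrees at most $2j$. Moreover $\ell a_j$ is $k$-integral, by the first paragraph. Replace $a$ by $a-a_j$ and continue. The partial sums of the $h_j$ stabilize on each Postnikov section, so the Milnor sequence provides a map inducing $a$. ∎

*Proof of Theorem C.* If $I$ is realizable, choose $f$ by Proposition 4.3. Its effect on $\pi_*W_k$ has the required properties, by Lemma 6.2.

Conversely, realize each of the given maps by Lemma 6.2. Their product defines a good $f\in\Gamma$ which sends the Hurewicz image of $\pi_*W$ into $I$. This image generates the ideal $\tilde X_*$ rationally, and $R_*/I$ is torsion-free. So $I(f)\subseteq I$. Both ideals have type $J$, so they are equal, and $A(f)$ realizes $I$. ∎

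## 7. Real lifts

Let $p=2$, $V=1+2\sigma$ and $\bar R=MU_{\mathbb R(2)}^{\wedge m}$, with underlying ring $R$. We use equivariant little disk algebras in $\bar R$-modules as in [QZ1]. Their tensor products and sifted colimits are computed on modules, and commute with passage to underlying spectra.

A $C_2$-spectrum $E$ is *strongly even* if, for all $i$, the Mackey functor $\underline\pi_{i\rho-1}E$ vanishes and the restriction $\pi^{C_2}_{i\rho}E\to\pi^e_{2i}E$ is bijective. We use the following results.

* **(R1)** A map of strongly even spectra that is an underlying equivalence is an equivalence [HM, Lemma 3.4].
* **(R2)** The spectrum $\bar R$ is strongly even, and its slices are wedges of spectra $\Sigma^{i\rho}H\underline{\mathbb Z}_{(2)}$ with $i\geq0$ [HHR].
* **(R3)** For $\bar W_k=\Omega^\infty\Sigma^{k\rho}MU_{\mathbb R}$, the module $H\underline{\mathbb Z}\wedge\bar W_{k+}$ is a wedge of modules $\Sigma^{i\rho}H\underline{\mathbb Z}$ [HH].
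* **(R4)** Let $E$ be a strongly even $C_2$-commutative $\bar R$-algebra. Let $Y$ be a $2\rho$-fold loop space such that $H\underline{\mathbb Z}\wedge B^{2\rho}Y$ is a finite type wedge of modules $\Sigma^{i\rho}H\underline{\mathbb Z}$. Then restriction is a bijection from homotopy classes of $\mathbb E_{2\rho}$-$\bar R$-algebra maps $\bar R[Y]\to E$ to homotopy classes of $\mathbb E_4$-$R$-algebra maps between the underlying algebras. This is [QZ1, Theorem E] for the Thom spectrum of the trivial map.

**Lemma 7.1.** *Strongly even spectra are closed under extensions, filtered colimits, and cofibres of maps that are injective on underlying homotopy.*

*Proof.* We use the gap criterion of Greenlees [Gr]. The cofibre sequence $C_{2+}\to S^0\to S^\sigma$ gives an exact sequence
$$\pi^{C_2}_{(i+1)\rho-1}\to\pi^{C_2}_{i\rho}\to\pi^e_{2i}\to\pi^{C_2}_{(i+1)\rho-2}\to\pi^{C_2}_{i\rho-1}.$$
So a spectrum is strongly even exactly when its underlying homotopy is even and $\pi^{C_2}_{*\rho-1}=\pi^{C_2}_{*\rho-2}=0$. This proves the first two claims.

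A cofibre as in the third claim has even underlying homotopy and $\pi^{C_2}_{*\rho-1}=0$, by the long exact sequence. Its restriction maps are therefore injective. They are surjective because every underlying class comes from the target of the original map. ∎

Let $S$ be an $\mathbb E_2$-algebra in $\bar R$-modules. For classes $\bar z_i\in\pi^{C_2}_{*\rho}S$, put
$$S/(\bar z_i)=\operatorname{colim}_n\ S/\bar z_1\otimes_S\cdots\otimes_SS/\bar z_n .$$
This construction commutes with base change along $\mathbb E_2$-maps, since such base change is monoidal.

**Lemma 7.2.** *Suppose $S$ is strongly even and the underlying classes $z_i$ form a regular sequence. Then $S/(\bar z_i)$ is strongly even. If $A$ is a strongly even $\mathbb E_1$-$S$-algebra whose unit induces $\pi^e_*S/(z_i)\cong\pi_*^eA$, then $A\simeq S/(\bar z_i)$ as $S$-modules.*

*Proof.* The first claim follows from Lemma 7.1. For the second, each $\bar z_i$ vanishes in $A$ by strong evenness, so the unit extends over $S/\bar z_i$. Multiplying these extensions and passing to the colimit gives a map $S/(\bar z_i)\to A$. It is an underlying equivalence, so (R1) applies. ∎

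**Proposition 7.3.** *For every good $f\in\Gamma$ there is a strongly even $\mathbb E_V$-$\bar R$-algebra $\bar A(f)$ with underlying $\mathbb E_3$-$R$-algebra $A(f)$. As an $\bar R$-module,*
$$\bar A(f)\simeq\bar R/(\overline{f(t_j)}:j\in J).$$

*Proof.* Put $\bar W=\prod_{k\in K}\bar W_k$ and $\bar X=\bar R[\bar W]$. Both $\bar W$ and $B^{2\rho}\bar W=\prod_{k\in K}\bar W_{k+2}$ are colimits of their finite subproducts along split inclusions. By (R3), their homology is a wedge of modules $\Sigma^{i\rho}H\underline{\mathbb Z}$. It has finite type because the underlying homology does.

Smash the slice tower of $\bar R$ with $\bar W_+$. By (R2), the layers are wedges of spectra $\Sigma^{i\rho}H\underline{\mathbb Z}_{(2)}$, which are strongly even. The connectivity of the map from $\bar X$ to the $n$-th stage tends to infinity. So $\bar X$ is strongly even, by Lemma 7.1.

By (R4), the idempotent $e$ of §3 and the map $f$ lift to $\mathbb E_{2\rho}$-maps
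$$\bar e:\bar X\to\bar X,\qquad\bar f:\bar X\to\bar R .$$
The injectivity in (R4) gives $\bar e\bar e\simeq\bar e$. Define the strongly even $\mathbb E_{2\rho}$-$\bar R$-algebra
$$\bar P=\operatorname{colim}\big(\bar X\xrightarrow{\bar e}\bar X\xrightarrow{\bar e}\cdots\big).$$

The homotopy $\bar e\bar e\simeq\bar e$ defines a map $\kappa:\bar P\to\bar X$ which is $\bar e$ on each term. Put $\bar\iota=\bar e\kappa$. On underlying algebras, $r\kappa$ is an equivalence onto $P$, since both homotopy rings are the image of $e_*$. This equivalence identifies the underlying map of $\bar\iota$ with $\iota$.

Now $2\rho=1\oplus V$. Through the pairing $\mathbb E_1\otimes\mathbb E_V\to\mathbb E_{2\rho}$, the maps $\bar f\bar\iota$ and $\varepsilon\bar\iota$ are maps of associative algebras in $\mathbb E_V$-$\bar R$-algebras. Their two-sided bar construction
$$\bar A(f)=\bar R\otimes_{\bar P}\bar R$$
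is therefore an $\mathbb E_V$-$\bar R$-algebra; compare [QZ3, Lemma 2.7]. Its underlying algebra is $A(f)$.

It remains to identify the module. Since $2\rho$ contains a trivial plane, both maps $\bar P\to\bar R$ are $\mathbb E_2$-maps. Lemma 7.2, applied to $\varepsilon\bar\iota$, identifies the right-hand factor $\bar R$ with $\bar P/(\bar t_j:j\in J)$. Base change along $\bar f\bar\iota$ gives the stated quotient. It is strongly even by Proposition 4.2 and Lemma 7.2. ∎

*Proof of Theorem A.* If $B$ realizes $I$, then $B\simeq A(f)$ by Proposition 4.3, and $\bar A(f)$ is an $\mathbb E_V$-lift of $B$. Since $V$ contains a trivial line, $\bar A(f)$ is an $\mathbb E_1$-$\bar R$-algebra. Lemma 7.2 identifies it with $\bar R/(\bar y_j:j\in J)$ for the given generators of $I$.

Conversely, the underlying algebra of an $\mathbb E_V$-structure on this quotient is an $\mathbb E_3$-algebra realizing $I$. ∎

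*Proof of Corollary D(1).* At $p=2$, the set $J_n$ is closed and does not contain $1$, so Theorems A, B and C apply. Every $\Lambda_{2j}$ is nonzero, so Theorem B gives uncountably many realizable ideals.

The corresponding Real quotients are $\mathbb E_1$-$\bar R$-algebras. Inverting $\bar v_n$ is a symmetric monoidal localization of $\bar R$-modules. Fixed points and homotopy fixed points are lax symmetric monoidal, so they preserve $\mathbb E_1$-algebras. ∎

**Theorem 7.4.** *Let $G$ be a nontrivial cyclic $2$-group and let $J$ be closed. Any choice of generators $y_k\in\pi^e_{2k}MU^{((G))}_{(2)}$ for $k\in K$ extends to generators $y_j$ for $j\in J$ such that*
$$MU^{((G))}_{(2)}/(G\cdot\bar y_j:j\in J)$$
*is an $\mathbb E_1$-$MU^{((G))}_{(2)}$-algebra. Its fixed points for every subgroup are then $\mathbb E_1$-rings. The case $J=J_n$ gives forms of $BP^{((G))}\langle n\rangle$.*

*Proof.* Write $R_G=MU^{((G))}_{(2)}$, whose restriction to $C_2$ is $\bar R$, and write $N=N_{C_2}^G$. Choose $f\in\Gamma$ with $f(t_k)=y_k$, and set $y_j=f(t_j)$.

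Let $\mathbb S[\bar y]$ be the twisted monoid ring on the $\bar y_j$ [HHR, §2.4]. By Proposition 7.3, $\bar A(f)\simeq\bar R\otimes_{\mathbb S[\bar y]}\mathbb S$ as a module. The norm is symmetric monoidal and preserves sifted colimits, so
$$R_G\otimes_{N\bar R}N\bar A(f)\simeq R_G\otimes_{N\mathbb S[\bar y]}\mathbb S .$$
The left side is an $\mathbb E_1$-$R_G$-algebra. The right side is the stated quotient, by definition. ∎
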